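\documentclass[prb,amsmath,amssymb]{revtex4}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\h}{\mathcal{H}_{N,m,q}(\mu)}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{On the Forrester--Frankel conjecture for general potentials and every $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large $N$ behavior of the integrals
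$$
\int_{\Omega^N}\prod_{j<k}|x_j-x_k|^\beta\prod_{l=1}^N\Big(\omega_N(x_l)\prod_{i=1}^m|\mu_i-x_l|^{\beta q_i}\Big)dx,
$$
where $\Omega$ is a real interval, $\beta>0$ and $q_i>-1/\beta$. At $\beta=2$ they are Hankel determinants with Fisher--Hartwig singularities, and their asymptotics were conjectured by Forrester and Frankel. We prove the conjectured formula, and its extension to every $\beta$, for all polynomial potentials and many others, provided that the $q_i$ attached to each cut sum to an integer. The equilibrium measure may have several cuts, hard edges and critical points. An example shows that the condition on the cuts cannot be dropped. For the Hermite, Laguerre and Jacobi weights we also treat a nonintegral total exponent.
\end{abstract}

\maketitle

\section{Introduction}
Let $\beta>0$, let $\omega_N$ be a weight on an interval $\Omega\subseteq\R$, and write $\Delta_M$ for the Vandermonde determinant. The subject of this paper is the multiple integral
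\begin{equation}
H_{M,N,m,q}(\mu):=\int_{\Omega^M}|\Delta_M(x)|^\beta\prod_{l=1}^M\Big(\omega_N(x_l)\prod_{i=1}^m|\mu_i-x_l|^{\beta q_i}\Big)dx,
\label{H}
\end{equation}
where the $\mu_i$ are distinct and $q_i>-1/\beta$. We denote the integral with $m=0$ by $H_{M,N}$, put $|q|:=q_1+\dots+q_m$, and study
\begin{equation}
\h:=\frac{H_{N,N,m,q}(\mu)}{H_{N+|q|,N}}
\end{equation}
as $N\to\infty$. As it stands, this ratio makes sense only when $|q|$ is an integer. At $\beta=2$, Heine's identity turns (\ref{H}) into $M!$ times a Hankel determinant whose symbol has Fisher--Hartwig singularities at the $\mu_i$. No such structure is available for general $\beta$.

\subsection{Random matrix theory}
The probability density proportional to $|\Delta_N(x)|^\beta\prod_l\omega_N(x_l)$ defines a $\beta$-ensemble, and $H_{N,N,m,q}(\mu)/H_{N,N}$ is a joint moment of the modulus of its characteristic polynomial. The constants in our results come from the circular $\beta$-ensemble, which has density proportional to $\prod_{j<k}|e^{ix_j}-e^{ix_k}|^\beta$ on $(0,2\pi)^N$. For that ensemble, the Morris integral \cite{ForresterBook} states that
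\begin{equation}
\av{\prod_{l=1}^N|1-e^{ix_l}|^{\beta q}e^{\beta b(x_l-\pi)/2}}
=\prod_{k=0}^{N-1}\frac{\Gamma(1+\beta k/2)\,\Gamma(1+\beta q+\beta k/2)}{|\Gamma(1+\beta(q+ib+k)/2)|^2}
\sim A(q,b)\,N^{\beta(q^2+b^2)/2}
\label{Morris}
\end{equation}
for $q>-1/\beta$ and $b\in\R$. The last relation defines $A(q,b)>0$, and we set $A(q):=A(q,0)$. One has $A(1)=(\beta/2)^{\beta/2}/\Gamma(1+\beta/2)$. At $\beta=2$, $A(q)=G^2(1+q)/G(1+2q)$, where $G$ is Barnes' function.

\subsection{Impenetrable bosons}
For $\beta=2$ and a Gaussian weight, the square root of the $\beta$-ensemble density is the ground state of harmonically trapped impenetrable bosons. Other values of $\beta$ give the Calogero--Sutherland gas. The $n$-body density matrix of $N+n$ particles is an elementary factor times $\mathcal H_{N,2n,q}$ with every $q_i=1/2$; see \cite{Garoni} for $\beta=2$. Theorem \ref{main} below determines all these matrices at distinct points of a cut. For instance, the one-body density matrix of unit trace is
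$$
\sqrt{\omega_N(x)\omega_N(y)}\,\mathcal H_{N,2,(1/2,1/2)}(x,y)\sim\frac{A(1/2)^2}{A(1)}\,\frac{[\rho(x)\rho(y)]^{1/2-\beta/8}}{(2\pi N|x-y|)^{\beta/4}},
$$
where $\rho$ is the limiting particle density.

\subsection{Asymptotics of Hankel determinants and their $\beta$-analogues}
The following conjecture is due to Forrester and Frankel \cite{FF}. We give the form recorded by Garoni \cite{Garoni}.

\begin{conj}
Let $\beta=2$, let $\Omega$ be $\R$ or $(0,\infty)$, and let $\omega_N=e^{-NV}$, with $V$ a positive confining polynomial. If the $\mu_i$ are interior to the support of $\rho$, then
$$
\h\sim\prod_{j<k}|\mu_j-\mu_k|^{-2q_jq_k}\prod_{i=1}^m\frac{G^2(1+q_i)}{G(1+2q_i)}\,\frac{(2\pi N)^{q_i^2-q_i}\rho(\mu_i)^{q_i^2}}{\omega_N(\mu_i)^{q_i}}.
$$
\end{conj}

Garoni proved this for the Hermite and Laguerre weights and natural $q_i$. Riemann--Hilbert methods have since given asymptotics at $\beta=2$ for the Hermite weight \cite{Krasovsky}, for one-cut regular potentials \cite{BWW,Charlier}, for Laguerre and Jacobi type potentials \cite{CG}, and for multi-cut regular potentials, where theta functions appear \cite{CFWW}. All these works require the equilibrium measure to be regular.

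For general $\beta$ on the line, the results we know of concern the classical weights and even integer powers \cite{DL,SF}. Shen and Forrester \cite{SF} suggest that those formulas persist for other powers. Fractional moments for the Gaussian weight at $\beta=1,4$ were studied in \cite{Kivimae}. For the circular $\beta$-ensemble, Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} recently proved the Fisher--Hartwig formula for all $\beta$. Their proof uses the independent Verblunsky coefficients of that ensemble.

We consider weights $\omega_N=we^{-NV}$, $w\ge0$, that satisfy three conditions.
\begin{itemize}
\item[(H1)] There is a compactly supported probability density $\rho\in L^p$, $p>1$, such that
$\zeta(x):=V(x)-\beta\int\log|x-y|\rho(y)dy-\text{const}$ is nonnegative on $\Omega$ and vanishes on $\Omega\cap\supp\rho$.
\item[(H2)] The support of $\rho$ is the closure of an open set $U\subseteq\Omega$ with finitely many components, on which $\rho$ and $w$ are positive and $C^\infty$.
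\item[(H3)] $\int\rho|\log w|<\infty$, and for each $k$ the function $(1+|x|)^kwe^{-N\zeta}$ is integrable on $\Omega$ when $N$ is large.
\end{itemize}
A \emph{cut} is a connected component of $\supp\rho$. It may contain several components of $U$.

For real analytic $V$ on $\R$ with $V/\log|x|\to\infty$, the equilibrium density is the square root of the negative part of a real analytic function \cite{DKM}. Thus (H1)--(H3) hold with $w=1$ and $U=\{\rho>0\}$. The substitution $x=u^2$ gives the same conclusion for confining polynomials on $(0,\infty)$, with $w=x^\alpha$, $\alpha>-1$. Every potential in the conjecture is therefore covered.

\begin{theorem}\label{main}
Let $\beta>0$, assume (H1)--(H3), and let $\mu_1,\dots,\mu_m\in U$ and $q_i>-1/\beta$. Suppose that on each cut the $q_i$ sum to an integer. Then
\begin{equation}
\h\sim\prod_{j<k}|\mu_j-\mu_k|^{-\beta q_jq_k}\prod_{i=1}^m\frac{A(q_i)}{A(1)^{q_i}}\,[2\pi N\rho(\mu_i)]^{\beta(q_i^2-q_i)/2}\left[\frac{\rho(\mu_i)}{\omega_N(\mu_i)}\right]^{q_i}.
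\label{FF}
\end{equation}
\end{theorem}

At $\beta=2$ this is the conjectured formula. The hypothesis holds for any potential if the $q_i$ are integers. If there is one cut, it says only that $\h$ is defined. With several cuts it cannot be omitted: Section \ref{example} gives a quartic potential for which the conjecture is false. The next result allows $|q|$ to be fractional.

\begin{theorem}\label{fractional}
Assume (H1)--(H3), with a single cut of length $4\gamma$. Suppose that
\begin{equation}
H_{M+1,N}H_{M-1,N}/H_{M,N}^2\to\gamma^\beta\qquad\text{whenever $M-N$ is fixed}.
\label{second}
\end{equation}
Then (\ref{FF}) holds for all $\mu_i\in U$ and all real $q_i>-1/\beta$, if for nonintegral $a$ we define
\begin{equation}
H_{N+a,N}:=H_{N,N}^{1-a}\,H_{N+1,N}^{a}\,\gamma^{\beta a(a-1)/2}.
\label{interp}
\end{equation}
Condition (\ref{second}) holds for the weights $e^{-\beta Nx^2}$ on $\R$, $x^\alpha e^{-2\beta Nx}$ on $(0,\infty)$ and $x^\alpha(1-x)^{\alpha'}$ on $(0,1)$, where $\alpha,\alpha'>-1$.
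\end{theorem}

For the Hermite weight and $|\mu_i|<1$, Theorem \ref{fractional} reads
\begin{equation}
\frac{H_{N,N,m,q}(\mu)}{H_{N,N}}\sim\prod_{j<k}|2\mu_j-2\mu_k|^{-\beta q_jq_k}\prod_{i=1}^mA(q_i)N^{\beta q_i^2/2}\Big(2\sqrt{1-\mu_i^2}\Big)^{\beta(q_i^2-q_i)/2+q_i}e^{\beta q_iN(\mu_i^2-1/2-\log2)}.
\label{Hermite}
\end{equation}
Both theorems follow from Theorem \ref{circle}, which also allows jump singularities. Our exponents are real and we obtain no rate of convergence. In these two respects the works above say more in the cases they cover.

Section \ref{transport} derives an exact transport formula. Section \ref{local} proves a local law, and shows that the local statistics at distinct points are universal and independent. Section \ref{asymptotics} transports each singularity down to the scale $1/N$, where it contributes a universal constant that we read off from (\ref{Morris}).

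Several of the tools have known origins. The change of variables follows \cite{Johansson,Shcherbina,BFG,BLS}, and the local law adapts the loop equation argument of Bourgade, Mody and Pain \cite{BMP}. Slowly varying translations are a Mermin--Wagner device, used for Coulomb gases by Lebl\'e \cite{Leble}. Convexity was used to identify local statistics in \cite{BEY,EHL}; see \cite{Assiotis,CL} for recent uniqueness theorems. Our concentration argument is Maurey's \cite{Maurey}. Comparing an isolated singularity with a solvable model is an idea found in \cite{BF}.

\section{Transport formula}\label{transport}
We work on the circle $\T=\R/2\pi\mathbb Z$ and return to the line in Section \ref{line}. Put
$$
\ell(x):=\log|2\sin(x/2)|=-\sum_{k\ge1}\frac{\cos kx}{k},\qquad \cC f:=\ell'*f,\qquad\hat f(k):=\int_\T fe^{-ikx}dx.
$$
The operator $\cC$ multiplies $e^{ikx}$ by $-i\pi\sgn k$.

Let $\rho\in L^p(\T)$, $p>1$, be a probability density. Let $U$ be an open set with $\int_U\rho=1$, and let $\zeta\ge0$ vanish on $U$. Let $w\ge0$ satisfy $\int\rho|\log w|<\infty$ and $\int we^{-N_0\zeta}<\infty$ for some $N_0$. Assume that $\rho$ and $w$ are positive and smooth on $U$. We write $\av{\cdot}$ for the average in the $N$-particle $\beta$-ensemble on $\T$ with weight $we^{-N(\beta\ell*\rho+\zeta)}$. In terms of
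$$
\xi:=\sum_l\delta_{x_l},\qquad\nu:=\xi-N\rho\,dx,
$$
its density is proportional to
\begin{equation}
\exp\Big(\frac\beta2\iint_{x\ne y}\ell(x-y)\,d\nu(x)d\nu(y)-N\xi(\zeta)\Big)\prod_lw(x_l).
\label{pdf}
\end{equation}

Throughout Sections \ref{transport} and \ref{local}, except in Lemma \ref{smooth}, we allow $w$ to be replaced by $we^{f_N}$, where
\begin{equation}
\|f_N\|_\infty=O(\log N),\qquad\|f_N\|_{C^2}=N^{o(1)}.
\label{tilt}
\end{equation}
Marked points $s_j,\mu_j$ and functions $\phi$ may depend on $N$. The points and the supports stay in a fixed compact subset of $U$, and points with different indices stay a fixed distance apart. Constants $c,C$ do not depend on $N$ or on the large parameters $L,n$ used below. Estimates are asserted for $N$ large in terms of $L$ and $n$. We fix an even smooth function $\chi_0$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$, and we put
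$$
r:=e^{-\sqrt{\log N}},\qquad W:=\sqrt N+\sup\{\nu(g):\|g'\|_\infty\le1\}.
$$
Note that $W\le CN$ and that $W$ is $1$-Lipschitz in each $x_l$.

\begin{lemma}\label{apriori}
For $0\le a\le c$ we have $\langle e^{aW^2}\rangle\le e^{CaN\log N}$.
\end{lemma}
\begin{proof}
Jensen's inequality, relative to independent points with density $\rho$, shows that the integral of (\ref{pdf}) is at least $e^{-CN\log N}$. Let $\ell_\epsilon(x)=\log|1-e^{ix-\epsilon}|$, so that $\ell\le\ell_\epsilon+\epsilon/2$. Take $\epsilon=N^{-k_0}$, with $k_0\ge2$ so large that $\|(\ell-\ell_\epsilon)*\rho\|_\infty\le1/N$. Then
$$
\iint_{x\ne y}\ell(x-y)\,d\nu\,d\nu\le-\sum_{k\ge1}\frac{e^{-k\epsilon}}k|\hat\nu(k)|^2+CN\log N\le-cW^2+CN\log N,
$$
because $W^2\le2N+C\sum_{k\ge1}k^{-2}|\hat\nu(k)|^2$ and $|\hat\nu(k)|\le2N$. This proves the claim for one small $a$. Jensen's inequality gives it for all smaller $a$.
\end{proof}

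For a smooth real function $\phi$ with compact support in $U$, define
\begin{equation}
h_\phi:=\beta\cC\phi,\qquad\cE(\phi):=\sum_{k\ge1}k|\hat\phi(k)|^2,\qquad\cM(\phi):=\int\phi\,\Big[\log w+\Big(\frac\beta2-1\Big)\log\rho\Big]'dx.
\label{defs}
\end{equation}
The bilinear form of $\cE$ is $\cE(\phi,\phi_0)=-\iint\ell(x-y)\phi'(x)\phi_0'(y)\,dx\,dy=\beta^{-1}\int\phi\,h_{\phi_0}'$. If $|\phi'|\le N\rho/2$, the equation
\begin{equation}
N\int_x^{Tx}\rho=\phi(Tx)
\label{T}
\end{equation}
defines a diffeomorphism $T$ that is the identity off $\supp\phi$. It pushes $N\rho$ forward to $N\rho-\phi'$. We write $T\xi$ and $T\nu$ for push-forwards.

\begin{prop}\label{formula}
For every bounded or nonnegative function $\Psi$ of the configuration,
\begin{equation}
\av{e^{\nu(h_\phi)}\Psi(\xi)}=e^{\frac\beta2\cE(\phi)+\cM(\phi)}\av{\Psi(T\xi)\,e^R},\qquad
R=\frac\beta2\iint K\,d\nu\,d\nu+\nu(g_T)+O\Big(\frac{\|\phi'\|_2^2}N\Big).
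\label{transportformula}
\end{equation}
Here the last term is deterministic, $K(x,y):=\ell(Tx-Ty)-\ell(x-y)$, and $g_T:=(1-\frac\beta2)\log T'+\log(w\circ T/w)$.
\end{prop}
\begin{proof}
Substitute $Tx_l$ for $x_l$. This leaves $\xi(\zeta)$ unchanged and replaces $\nu$ by $T\nu-\phi'$. In the sum of $\nu(h_\phi)$ and the exponent of (\ref{pdf}), the terms linear in $T\nu$ cancel. Since $K(x,x)=\log T'(x)$, what remains of the interaction is
$$
\frac\beta2\Big[\iint_{x\ne y}\ell(x-y)\,d\nu\,d\nu+\iint K\,d\nu\,d\nu-\xi(\log T')+\cE(\phi)\Big].
$$
Together with the Jacobian and the change in $w$, the term $-\frac\beta2\xi(\log T')$ gives $\xi(g_T)=\nu(g_T)+N\int\rho g_T$. Put $\tilde\rho=\rho-\phi'/N$, so that $T'=\rho/\tilde\rho\circ T$. Then
$$
N\int\rho\log\frac{w\circ T}w=-\int\phi'\log w,\qquad N\int\rho\log T'=N\int(\rho\log\rho-\tilde\rho\log\tilde\rho)=\int\phi'\log\rho+O\Big(\frac{\|\phi'\|_2^2}N\Big).
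$$
An integration by parts yields $\cM(\phi)$.
\end{proof}

To first order in $T-\mathrm{id}$, the quadratic term in $R$ is described by
$$
\cA_\psi(\nu_1,\nu_2):=\iint(\psi(x)-\psi(y))\,\ell'(x-y)\,d\nu_1(x)d\nu_2(y),
$$
whose kernel is smooth when $\psi$ is. Lemma \ref{apriori} alone bounds this term only by $O(\log N)$. The next lemma improves this without any information on the ensemble outside $U$.

\begin{lemma}\label{smooth}
Let $w$ be fixed, and suppose $\|\phi\|_{C^k}=N^{o(1)}$ for every $k$. Then $\langle e^{\nu(h_\phi)}\rangle=e^{\frac\beta2\cE(\phi)+\cM(\phi)+o(1)}$.
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty(U)$ equal $1$ near $\supp\phi$. Put
$$
\sigma:=\chi\,\cC\nu,\qquad W_1:=\sum_k(1+|k|)^{-5}|\hat\sigma(k)|\le CW.
$$
If $\varphi$ is supported in $\supp\chi$ and $\|\varphi\|_{C^3}\le1$, its remainder in (\ref{transportformula}) is $O(W^2/N)$. Hence $\langle e^{\nu(h_\varphi)}\rangle\le N^C$ by Lemma \ref{apriori}. Take for $\varphi$ the functions $\pm c(1+|k|)^{-3}\chi\cos kx$ and $\pm c(1+|k|)^{-3}\chi\sin kx$. By convexity we obtain $\langle e^{cW_1}\rangle\le N^C$.

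Now let $T$ belong to $\phi$, and put $\psi=N(T-\mathrm{id})$. Expanding $K$ in $C^2(\T^2)$ gives
$$
R=\frac\beta{2N}\cA_\psi(\nu,\nu)+O(N^{-1+o(1)}W).
$$
For smooth $f$ of mean zero, $\cA_\psi(f,f)=2\int\psi f\,\cC f$ and $\cC^2f=-\pi^2f$. By continuity, therefore, $\cA_\psi(\nu,\nu)=-\pi^{-2}\cA_\psi(\cC\nu,\cC\nu)$. Since $\cC\nu-\sigma$ vanishes near $\supp\psi$, we have $\cA_\psi(\cC\nu-\sigma,\cC\nu-\sigma)=0$. Thus
$$
|\cA_\psi(\nu,\nu)|=\pi^{-2}|\cA_\psi(\sigma,2\cC\nu-\sigma)|\le N^{o(1)}W_1W.
$$
On the event $W_1\le N^{1/4}$ this gives $|R|\le N^{-1/4+o(1)}W^2/N$. The complementary event has probability at most $N^Ce^{-cN^{1/4}}$, while always $|R|\le N^{o(1)}W^2/N$. Lemma \ref{apriori} and the Cauchy--Schwarz inequality now give $\langle e^{|R|}\rangle\to1$.
\end{proof}

\section{Local statistics}\label{local}
\subsection{A local law}
Let $D_s$ be the primitive of $\nu$ that vanishes at $s$, so that $D_s(x)=\nu((s,x])$.

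\begin{prop}\label{locallaw}
There is $y_0>0$ with the following property. For each marked point $s$ there is a random variable $\Lambda_s\ge1+WN^{-3/4}$ such that $\langle e^{c\Lambda_s^2}\rangle\le C$ and
\begin{equation}
|D_s(x)|\le\Lambda_s\log^2(2+N|x-s|)+CW|x-s|\quad(|x-s|\le y_0),\qquad\int_\T|D_s|\le C(\Lambda_s\log^2N+W).
\label{LL}
\end{equation}
\end{prop}
\begin{proof}
Let $z=u+iy$, with $u$ in a compact subset of $U$ and $1/N\le y\le y_0$. Put
$$
f_z(x)=\tfrac12\cot\tfrac{x-z}2,\qquad\Sigma(z)=\nu(f_z),\qquad X=y\Sigma(z),\qquad B=y\,\xi(\im f_z)+Ny.
$$
The function $\im f_z$ is a Poisson kernel of integral $\pi$, and $|f_z|^2+|f_z'|\le Cy^{-1}\im f_z$. Let $\psi=\chi f_z$, where $\chi\in C_c^\infty(U)$ equals $1$ near the compact set. Then
\begin{equation}
y^2\xi(|\psi'|)+y^3\xi(|\psi f_z'|)+y^{3/2}\xi(|\psi|)\le CB.
\label{B}
\end{equation}
For a Lipschitz function $F$ of the configuration, integration by parts gives the loop equation
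\begin{equation}
\Big\langle F\mathcal L+\sum_l\psi(x_l)\partial_lF\Big\rangle=0,\qquad
\mathcal L=\tfrac\beta2\cA_\psi(\nu,\nu)-\beta N\nu(\cC(\psi\rho))+(1-\tfrac\beta2)\xi(\psi')+\xi(\psi w'/w).
\label{loop}
\end{equation}

The addition formula for the cotangent gives $\cA_{f_z}(\nu,\nu)=-\Sigma^2$, so $\cA_\psi(\nu,\nu)=-\Sigma^2+O(NW)$. Let $\rho_z$ be the value at $z$ of the second order Taylor polynomial of $\rho$ at $u$. Then $(\chi\rho-\rho_z)f_z$ is bounded in $C^2$, and $\cC f_z-i\pi f_z$ is constant. Hence $\nu(\cC(\psi\rho))=i\pi\rho_z\Sigma+O(W)$. Also $\sqrt y\,|w'/w|\le1+yW$ on $\supp\chi$. Therefore
$$
y^2\mathcal L=-\tfrac\beta2XZ+O\big(B(1+yW)\big),\qquad Z:=X+2\pi iNy\rho_z.
$$
Since $\int\rho\im f_z\to\pi\rho(u)$ uniformly as $y\to0$, we have $\im Z\ge cB$ if $y_0$ is small.

Let $Y=(|X|-C_1(1+yW))_+$ with $C_1$ a large constant, and take $F=Y^{2k}/X$ for an integer $k\ge1$. Then $-\im(Fy^2\mathcal L)\ge cBY^{2k}$. By (\ref{B}) and $Y\le|X|$, we also have $y^2|\sum_l\psi(x_l)\partial_lF|\le CkBY^{2k-2}$. So (\ref{loop}) gives
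$$
\langle BY^{2k}\rangle\le Ck\langle BY^{2k-2}\rangle.
$$
Now $Ny\le B\le Y+CNy$ and $Ny\ge1$. The case $k=1$ shows that $\langle Y\rangle\le C$, so $\langle B\rangle\le CNy$. Iteration gives $\langle Y^{2k}\rangle\le C^kk!$. Thus
\begin{equation}
|\Sigma(z)|\le\frac{Y(z)+C}y+CW,\qquad\langle e^{cY(z)^2}\rangle\le C.
\label{Sigma}
\end{equation}

Let $x=s+k/N$, where $k\neq0$ is an integer and $y=|k|/N\le y_0$. Cauchy's theorem gives
$$
\pi D_s(x)=\int_0^y\re[\Sigma(s+iv)-\Sigma(x+iv)]\,dv+\int_s^x\im\Sigma(u+iy)\,du.
$$
At heights at least $1/N$ we use (\ref{Sigma}). Below that height we use the pointwise estimate
$$
\int_0^{1/N}\re f_{u+iv}\,dv=N^{-1}\re f_{u+i/N}+O(N^{-1}\im f_{u+i/N}),
$$
which bounds the contribution by $C(1+Y(u+i/N))$, for $u=s$ and $u=x$. It follows that $(|D_s(x)|-CW|x-s|)_+$ has sub-Gaussian norm $O(\log(2+|k|))$. After division by $\log^2(2+|k|)$, the supremum over $k$ is sub-Gaussian by a union bound. So is $WN^{-3/4}$, by Lemma \ref{apriori}. Since $\xi$ is a positive measure, the bound extends between the grid points, after decreasing $y_0$. This proves the first estimate in (\ref{LL}). The second follows from the first, because some constant is within $W$ of $D_s$ in $L^1(\T)$.
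\end{proof}

When several points are marked we write $\Lambda=\max_j\Lambda_{s_j}$. We first use the local law to control the remainder in Proposition \ref{formula} down to the scale $L/N$.

\begin{lemma}\label{remainder}
Let $L$ be large. Suppose $\phi$ is smooth and supported in $\bigcup_j[\mu_j-r,\mu_j+r]$, and that $|\phi^{(k)}(x)|\le C(L/N+|x-\mu_j|)^{-k}$ on the $j$th interval for $k=1,2,3$. Then $\langle e^{c\sqrt L|R|}\rangle\le C$.
\end{lemma}
\begin{proof}
Put $s_j=T^{-1}\mu_j$, $\delta(x)=L/N+\min_j|x-s_j|$ and $v=T-\mathrm{id}$. We have $|v|\le CN^{-1}\log N$, and $v=0$ where $\delta>2r$. From $T'=\rho/\tilde\rho\circ T$ we get $T'=1+O(1/L)$, and then
$$
|v^{(k)}|\le CN^{-1}\delta^{-k},\qquad k=1,2,3.
$$

Suppose $\delta(x)\le\delta(y)$. Then $K$ vanishes near $(x,y)$ unless $\delta(x)\le2r$. If $|x-y|\le\delta(y)/2$, Taylor's formula gives $|\partial_x\partial_yK|\le CN^{-1}\delta(y)^{-3}$. Otherwise we use
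$$
|\partial_x\partial_yK|\le\frac C{|x-y|^2}\Big(|v'(x)|+|v'(y)|+\frac{|v(x)-v(y)|}{|x-y|}\Big),\qquad|v(x)-v(y)|\le\frac CN\log(N|x-y|).
$$
In both cases
$$
|\partial_x\partial_yK|\le\frac{C\log(N\delta(x))}{N\delta(x)\delta(y)^2}\le\frac CN\varpi(x)\varpi(y),\qquad\varpi:=\frac{\log(N\delta)}{\delta^{3/2}(1+\delta/r)^{1/4}}.
$$
Similarly $|g_T|+|g_T'|\le C(NL)^{-1/2}\varpi$, and $\|\phi'\|_2^2/N\le C/L$.

Take a smooth partition of unity $\{\chi_j\}$ with $\chi_j=1$ on a neighborhood of $\mu_j$ of fixed size. The same bounds hold for $\chi_j(x)\chi_k(y)K$ and $\chi_jg_T$. Indeed, if $\chi_j'(x)\ne0$ then $v$ vanishes near $x$, and $\partial_yK=O(1/(N\delta(y)))$ vanishes unless $\delta(y)\le 2r$. Integrate each piece by parts, using the primitive $D_{s_j}$ on $\supp\chi_j$. With (\ref{LL}) this gives
$$
|R|\le\frac CL+\frac CN\Big(\sum_j\int_{\supp\chi_j}\varpi|D_{s_j}|\Big)^2\le C\Big(\Lambda^2\,\frac{\log^6L}L+r^{1/2}\log^2N\,\frac{W^2}N\Big).
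$$
Since $r^{1/2}\log^3N\to0$, the claim follows from Proposition \ref{locallaw} and Lemma \ref{apriori}.
\end{proof}

Negative exponents require one more estimate. Put $\lambda_j(x):=\max\{0,-\log(N|x-s_j|)\}$.

\begin{lemma}\label{negative}
For each $0<a<1$, the average $\langle\exp(a\sum_j\xi(\lambda_j))\rangle$ is bounded.
\end{lemma}
\begin{proof}
Given $\epsilon>0$, choose an odd increasing bijection $t$ of $[-1,1]$ with $t'\le1+\epsilon$ and $t'|t|^{-a}\le C_\epsilon$. One can take $t(u)$ proportional to $u^{1/(1-a)}$ for small $u>0$, and linear afterwards. Move each particle within $1/N$ of $s_j$ by the substitution $x\mapsto x+v(x)=s_j+t(N(x-s_j))/N$, and put $v=0$ elsewhere. Then $v'\le\epsilon$ and $|v|\le\epsilon/N$. At most $C\Lambda$ particles move. For each of them, the Jacobian times the new value of $e^{a\lambda_j}$ is at most $C_\epsilon$.

By concavity of $\ell$, the interaction of a pair increases by at most $\beta(v(x)-v(y))\ell'(x-y)$. Pairs lying within $2/N$ of the same $s_j$ contribute at most $C\epsilon\Lambda^2$ in total. The other pairs and the external weight contribute, for each particle $x$ that moves near $s_j$, at most
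$$
\beta v(x)\int_{|y-s_j|>2/N}\ell'(x-y)\,d\nu(y)+C\le C\epsilon\Lambda+C,
$$
by (\ref{LL}). The average in question is therefore at most $\langle\exp(C\epsilon\Lambda^2+C_\epsilon'\Lambda)\rangle$, which is bounded when $\epsilon$ is small.
\end{proof}

\subsection{Universality and independence}
Let $\Pi_s$ be the point process $\{N\rho(s)(x_l-s)\}$, where $x_l-s$ is taken in $(-\pi,\pi]$.

\begin{prop}\label{universal}
The processes $\Pi_{s_1},\dots,\Pi_{s_m}$ converge jointly in law to independent copies of a stationary point process, whose law depends only on $\beta$.
\end{prop}
\begin{proof}
They are tight by (\ref{LL}). For $0\le g\in C_c^\infty(\R)$ put $F_g(\Pi,a)=\exp(-\sum_{u\in\Pi}g(u-a))$. We prove two claims.

(i) For fixed $a_j$ and $g_j$, the difference $\langle\prod_jF_{g_j}(\Pi_{s_j},a_j)\rangle-\langle\prod_jF_{g_j}(\Pi_{s_j},0)\rangle$ tends to zero.

(ii) There are numbers $c_n(g)$, depending only on $\beta,n,g$, such that $\frac1n\int_0^nF_g(\Pi_s,a)\,da-c_n(g)\to0$ in probability as $N\to\infty$ and then $n\to\infty$.

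Average (i) over $a_j\in[0,n]$ and apply (ii). We find that $c_n(g)$ has a limit $c(g)$, and that the joint Laplace functional converges to $\prod_jc(g_j)$. The limit is stationary by (i). So the claims imply the proposition.

\emph{Proof of (i).} For a large integer $L$ take
$$
\phi(x)=\sum_j\frac{a_j}L\sum_{i=1}^L\chi_0\Big(\frac{N(x-s_j)}{2^iL}\Big).
$$
Lemma \ref{remainder} applies to $\phi$ and $2\phi$, and $\cM(\phi)=o(1)$. Terms $i,i'$ at the same point have mutual energy $O(L^{-2}2^{-|i-i'|})$, and terms at different points have mutual energy $o(1)$. So $\cE(\phi)\le C/L$. Proposition \ref{formula} with $\Psi=1$, applied to $\phi$ and $2\phi$, shows that $\langle(e^{\nu(h_\phi)}-1)^2\rangle\to0$ as $N\to\infty$ and then $L\to\infty$. The same proposition then shows that the total variation distance between the laws of $\xi$ and $T\xi$ tends to zero. On a given compact set, and for $L$ large, $T$ translates $\Pi_{s_j}$ by $a_j+o(1)$. This proves (i).

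\emph{Proof of (ii).} Let $x_1<\dots<x_{n+1}$ be the first particles to the right of $s$, and put
$$
z_i=(n+1)\frac{x_i-s}{x_{n+1}-s},\qquad\kappa=n^{1/10},\qquad\cG=\{0<z_1<\dots<z_n<n+1:|z_i-i|\le\kappa\}.
$$
The event $\Lambda_s\le\log n$ has probability tending to one. On it, $N\rho(s)(x_i-s)=i+O(\log^3n)$ for $i\le n+1$, and hence $z\in\cG$.

Condition on the set $\mathcal O$ of all particles other than $x_1,\dots,x_n$, and put $I=(s,x_{n+1})$. As long as $|I|=O(n/N)$, the conditional density of $z$ is proportional, up to a factor $1+o(1)$ as $N\to\infty$, to $|\Delta_n(z)|^\beta\prod_ie^{Q(z_i)}$. In the original variable,
$$
\frac{dQ}{dx}=\beta\int_{\T\setminus I}\ell'(x-y)\,d\nu(y)-\beta N\,\mathrm{p.v.}\!\int_I\ell'(x-y)\rho(y)\,dy+\frac{w'(x)}{w(x)}.
$$
Integrate the first term by parts using (\ref{LL}), and pass to the variable $z$. On the event above we obtain
\begin{equation}
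|Q'(z)-Q_0'(z)|\le\frac\kappa{\min(z,n+1-z)},\qquad Q_0(z):=-\beta z\log z-\beta(n+1-z)\log(n+1-z).
\label{Q}
\end{equation}
Also $Q''\le o(1)$, since $\ell$ is concave. These properties depend only on $\mathcal O$, and we fix an $\mathcal O$ that has them.

Let $z^*=(1,\dots,n)$ and $\cG'=(1-n^{-2})\cG+n^{-2}z^*\subset\cG$. The log-density is concave up to $o(1)$, and its gradient at $z^*$ has entries $O(\kappa)$. On $\cG$ it therefore exceeds its value at $z^*$ by at most $Cn\kappa^2$. By concavity, the contraction of $\cG$ onto $\cG'$ lowers it by at most $C\kappa^2/n+o(1)$. The Jacobian is $(1-n^{-2})^n$. Hence $z\in\cG'$ with probability tending to one.

Let $\mathsf P_n$ be the probability measure on the convex set $\cG'$ with density proportional to $|\Delta_n(z)|^\beta\prod_ie^{Q_0(z_i)}$. It depends only on $\beta$ and $n$. On $\cG'$ all points are at least $n^{-2}$ from the ends of $(0,n+1)$. So by (\ref{Q}), $\sum_i(Q-Q_0)(z_i)$ oscillates there by at most $C\kappa^2\log n$. Consequently
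\begin{equation}
\mathrm{Prob}(z\in S\mid\mathcal O)\le e^{C\kappa^2\log n}\,\mathsf P_n(S)\qquad\text{for }S\subset\cG'.
\label{compare}
\end{equation}

Define $J(z)=\frac1n\int_\R(1-F_g(z,a))\,da$, a function of the gaps $d_i=z_{i+1}-z_i$. Write $F_g=F_-F_+$, the factors coming from the two sides of the $i$th gap. In
$$
1-F_g=(1-F_-)+(1-F_+)-(1-F_-)(1-F_+),
$$
only the integral of the last term depends on $d_i$. That term is supported on an interval of bounded length and involves $O(\kappa)$ particles. Thus $|\partial J/\partial d_i|\le C\kappa/n$ whenever $|z_l-l|\le\kappa$ for all $l$. It follows that the average in (ii) equals $1-J(z)+O(\kappa^2/n)$ on the event $\Lambda_s\le\log n$. Moreover, for $z,z'\in\cG'$, the bound $d_i\le3\kappa$ and the Cauchy--Schwarz inequality give
$$
|J(z)-J(z')|^2\le\frac{C\kappa^3}n\sum_i\frac{(d_i-d_i')^2}{(d_i+d_i')^2}\le\frac{C\kappa^3}n\,\mathcal D(z,z'),\qquad\mathcal D(z,z'):=\sum_i\log\frac{d_i+d_i'}{2\sqrt{d_id_i'}}.
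$$
Since $Q_0$ is concave, the density of $\mathsf P_n$ at $(z+z')/2$ is at least $e^{\beta\mathcal D}$ times the geometric mean of its values at $z$ and $z'$. The Pr\'ekopa--Leindler inequality therefore gives
$$
\mathsf P_n(S)\,\mathsf P_n(S')\le\exp\Big(-2\beta\inf_{S\times S'}\mathcal D\Big).
$$
Let $1-c_n(g)$ be a median of $J$ under $\mathsf P_n$. Taking level sets of $J$ for $S$ and $S'$, we get
$$
\mathsf P_n\big(|1-J-c_n(g)|>\epsilon\big)\le4e^{-c\epsilon^2n/\kappa^3}.
$$
As $n/\kappa^3\gg\kappa^2\log n$, this and (\ref{compare}) prove (ii).
\end{proof}

\section{Asymptotics}\label{asymptotics}
\subsection{Singularities on the circle}
We now allow $\phi$ to be singular. Put
$$
\Phi_j(u):=\chi_0(u)\Big(\frac{q_j}2\sgn u+\frac{b_j}\pi\log|u|\Big),\qquad q_j>-1/\beta,\quad b_j\in\R,
$$
and suppose that $\phi-\sum_j\Phi_j(\cdot-\mu_j)$ is smooth. Then $h_\phi$ is smooth away from the $\mu_j$. Near $\mu_j$ it differs by a smooth function from
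$$
\beta q_j\log|x-\mu_j|-\tfrac\pi2\beta b_j\sgn(x-\mu_j).
$$
We keep the definitions of $h_\phi$ and $\cM(\phi)$ in (\ref{defs}), and renormalize the energy:
$$
\cE(\phi):=\lim_{\epsilon\to0}\Big[\sum_{k\ge1}ke^{-k\epsilon}|\hat\phi(k)|^2+\sum_j(q_j^2+b_j^2)\log\epsilon\Big].
$$
The limit exists because $k\hat\phi(k)+\sum_j(b_j+iq_j)e^{-ik\mu_j}$ decays rapidly as $k\to+\infty$.

\begin{theorem}\label{circle}
For the ensemble (\ref{pdf}), and $\phi$ as above with compact support in $U$,
\begin{equation}
\av{e^{\nu(h_\phi)}}\sim e^{\frac\beta2\cE(\phi)+\cM(\phi)}\prod_{j=1}^mA(q_j,b_j)\,[2\pi N\rho(\mu_j)]^{\beta(q_j^2+b_j^2)/2}.
\label{circleformula}
\end{equation}
For fixed $q_j,b_j$ this is uniform when the $\mu_j$ stay separated, $\supp\phi$ stays in a compact subset of $U$, and $\phi-\sum_j\Phi_j(\cdot-\mu_j)$ stays bounded in $C^\infty$.
\end{theorem}
\begin{proof}
Fix a large $L$, put $\eta_j=L/(N\rho(\mu_j))$, and write $\phi=\phi_0+\phi_1+\phi_2$, where
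$$
\phi_1+\phi_2=\sum_j\Phi_j\Big(\frac{x-\mu_j}r\Big),\qquad\phi_2=\sum_j\Phi_j\Big(\frac{x-\mu_j}{\eta_j}\Big).
$$
Both $\phi_0$ and $\phi_1$ are smooth. The first satisfies the hypothesis of Lemma \ref{smooth}, and the second that of Lemma \ref{remainder}. Moreover $\|h_{\phi_0}\|_\infty\le C\log^2(1/r)=C\log N$, so $h_{\phi_0}$ satisfies (\ref{tilt}).

Let $\av{\cdot}_*$ denote the average with $w$ replaced by $we^{h_{\phi_0}}$. Then
$$
\langle e^{\nu(h_\phi)}\rangle=\langle e^{\nu(h_{\phi_0})}\rangle\,\langle e^{\nu(h_{\phi_1})}e^{\nu(h_{\phi_2})}\rangle_*.
$$
Apply Lemma \ref{smooth} to the first factor. To the second apply Proposition \ref{formula}, with $\phi_1$ and $\Psi=e^{\nu(h_{\phi_2})}$. The new weight adds $\beta\cE(\phi_1,\phi_0)$ to $\cM(\phi_1)$, and
$$
\Psi(T\xi)=e^{Y+\beta\cE(\phi_1,\phi_2)},\qquad Y:=\nu(h_{\phi_2}\circ T).
$$
Since $\|\phi_2\|_1=O(L/N)$, both $\cE(\phi_0,\phi_2)$ and $\cM(\phi_2)$ are $o(1)$. Collecting terms,
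\begin{equation}
\av{e^{\nu(h_\phi)}}=e^{\frac\beta2\cE(\phi)-\frac\beta2\cE(\phi_2)+\cM(\phi)+o(1)}\av{e^{Y+R}}_*.
\label{split}
\end{equation}
By scaling, and because $\ell(x)-\log|x|$ is smooth near zero,
\begin{equation}
\cE(\phi_2)=\sum_j\big[(q_j^2+b_j^2)\log\eta_j+\mathsf e(q_j,b_j)\big]+o(1)
\label{scaling}
\end{equation}
for a universal function $\mathsf e$.

\emph{Bounds on $Y$.} Put $s_j=T^{-1}\mu_j$. The $j$th term of $h_{\phi_2}$ equals $\Theta_j((x-\mu_j)/\eta_j)$, up to $O(\eta_j)$ in $C^1$, where
$$
\Theta_j(u)=\beta\,\mathrm{p.v.}\!\int\frac{\Phi_j(v)}{u-v}\,dv.
$$
At infinity $\Theta_j=O(1/u)$ and $\Theta_j'=O(1/u^2)$. By the bounds on $T$ in the proof of Lemma \ref{remainder}, the composition of this term with $T$ is $-\beta q_j\lambda_j+g_j$, where $g_j$ is bounded, continuous except at $s_j$, and satisfies
$$
|g_j'(x)|\le C\min\Big(N,\ \frac1{|x-s_j|},\ \frac L{N|x-s_j|^2}\Big).
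$$
Integration by parts against $D_{s_j}$ gives $|Y+\beta\sum_jq_j\xi(\lambda_j)|\le C\Lambda\log^3L$. Choose $p_0>1$ with $p_0\beta q_j>-1$ for all $j$. Lemma \ref{negative} and Proposition \ref{locallaw}, with the inequalities of H\"older and Jensen, yield
\begin{equation}
\langle e^{p_0Y}\rangle_*\le e^{C\log^6L},\qquad\langle e^Y\rangle_*\ge e^{-C\log^3L}.
\label{moments}
\end{equation}
By Lemma \ref{remainder} and H\"older's inequality, the event $|R|>L^{-1/4}$ contributes at most $e^{C\log^6L-cL^{1/4}}$ to $\langle e^{Y+|R|}\rangle_*$. Hence
\begin{equation}
\langle e^{Y+R}\rangle_*=\langle e^Y\rangle_*\big(1+O(L^{-1/4})\big).
\label{dropR}
\end{equation}

\emph{The limit of $Y$.} Use the coordinates $u=N\rho(s_j)(x-s_j)$ and $v=N\rho(\mu_j)(Tx-\mu_j)$. By (\ref{T}), locally uniformly,
$$
u=v-\big(1-\chi_0(v/L)\big)\Big(\frac{q_j}2\sgn v+\frac{b_j}\pi\log|v/L|\Big)+o(1).
$$
So the $j$th term of $h_{\phi_2}\circ T$ converges to a function of $u$ that depends only on $\beta,q_j,b_j,L$. The convergence is locally uniform for $u\ne0$, with a logarithmic bound at $u=0$. Cut this term off smoothly at $|u|=L'\ge L$. By (\ref{LL}), this changes $Y$ by at most $C\Lambda(L\log^2L'/L'+o(1))$.

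The limit process of Proposition \ref{universal} is stationary, so it almost surely has no point at $0$. That proposition therefore shows that $Y$ converges in law to a sum of $m$ independent variables. The law of the $j$th depends only on $\beta,q_j,b_j,L$. By (\ref{moments}), $e^Y$ is uniformly integrable, so $\langle e^Y\rangle_*$ converges to a product of $m$ positive universal constants.

Combining this with (\ref{split}), (\ref{scaling}) and (\ref{dropR}), we obtain (\ref{circleformula}) up to a factor $1+O(L^{-1/4})$, with each $A(q_j,b_j)$ replaced by a constant $A_L(q_j,b_j)$. These constants depend on $\beta$, but not otherwise on the ensemble, nor on $\phi$.

\emph{The constant.} Take $U=\T$, $\rho=1/2\pi$, $w=1$, $\zeta=0$ and
$$
\phi(x)=q\,\frac{\pi-x}{2\pi}+\frac b\pi\,\ell(x),\qquad0<x<2\pi.
$$
Then $h_\phi=\beta q\ell+\beta b(x-\pi)/2$ and $\cE(\phi)=\cM(\phi)=0$. The average is the one in (\ref{Morris}), so $A_L(q,b)\to A(q,b)$ as $L\to\infty$. This proves (\ref{circleformula}). Uniformity follows because $\mu_j$ and $\phi$ were allowed to depend on $N$.
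\end{proof}

\subsection{Singularities on the line}\label{line}
Assume (H1)--(H3). By a \emph{charge} we mean a measure $\tau=\sum_jq_j\delta_{\mu_j}+f\,dx$ with $\mu_j\in U$, $q_j>-1/\beta$ and real $f\in C_c^\infty(U)$. We call it smooth if it has no atoms. Put
$$
P_\tau(x)=\int\log|x-y|\,d\tau(y),\qquad\mathcal I(\tau)=\iint_{x\ne y}\log|x-y|\,d\tau(x)d\tau(y).
$$
Let $H_{M,N}[\tau]$ be the integral $H_{M,N}$ with $\omega_N$ replaced by $\omega_Ne^{\beta P_\tau}$. For fixed $M-N$ define
$$
\cZ_M(\tau):=H_{M,N}[\tau]\,
\frac{\exp\big(\frac\beta2\mathcal I(\tau)+\int[\log\omega_N+(\frac\beta2-1)\log\rho]\,d\tau\big)\,\big[A(1)(2\pi N)^{\beta/2}\big]^{\tau(\R)}}{\prod_jA(q_j)[2\pi N\rho(\mu_j)]^{\beta q_j^2/2}}.
$$
Formula (\ref{FF}) is the statement that $\cZ_N(\sum_jq_j\delta_{\mu_j})\sim H_{N+|q|,N}$.

\begin{lemma}\label{charges}
(a) If $\tau$ and $\tau'$ have the same mass on each component of $U$, then $\cZ_M(\tau)\sim\cZ_M(\tau')$.

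(b) If $\tau$ is smooth and $\tau_1$ is a smooth unit charge on one component of $U$, then $\cZ_M(\tau+\tau_1)\sim\cZ_{M+1}(\tau)$.

(c) In (a) it suffices that the masses agree on each cut.
\end{lemma}
\begin{proof}
(a) We may assume that $\tau'$ is smooth. Put $x=\tan(\theta/2)$ and $\jmath=dx/d\theta$. Then $|x-x'|=\sqrt{\jmath(x)\jmath(x')}\,|e^{i\theta}-e^{i\theta'}|$. The $N$-particle ensemble takes the form (\ref{pdf}), with density $\rho\jmath$, weight $w\jmath^{1-\beta/2}$ and the same $\zeta$. The primitive $\phi$ of $\sigma=\tau-\tau'$ has compact support in $U$, and $h_\phi-\beta P_\sigma$ is constant. All powers of $\jmath$ cancel in Theorem \ref{circle}, which becomes
$$
\av{e^{\beta\nu(P_\sigma)}}\sim\exp\Big(-\frac\beta2\mathcal I(\sigma)-\int\Big[\log w+\Big(\frac\beta2-1\Big)\log\rho\Big]d\sigma\Big)\prod_jA(q_j)[2\pi N\rho(\mu_j)]^{\beta q_j^2/2}.
$$
Apply this with $M$ in place of $N$, and with $we^{(M-N)V+\beta P_{\tau'}}$ in place of $w$. The new weight still satisfies (H1)--(H3). By (H1), $\beta\int\rho P_\sigma=\int V\,d\sigma$. The result rearranges to (a).

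(b) Let $\chi\ge0$ be a smooth bump in the given component. Integrating over one particle last gives the exact identity
$$
\cZ_{M+1}(\tau)\av{\chi(x_1)}=\int\chi(s)\rho(s)\,\cZ_M(\tau+\delta_s)\,ds.
$$
The average is in the ensemble of $M+1$ particles with weight $\omega_Ne^{\beta P_\tau}$, and it tends to $\int\chi\rho$ by Lemma \ref{apriori}. By (a) and the uniformity in Theorem \ref{circle}, $\cZ_M(\tau+\delta_s)\sim\cZ_M(\tau+\tau_1)$ uniformly on $\supp\chi$.

(c) We use the following consequence of convexity:
\begin{equation}
\text{if $f_N(a)+\epsilon a^2$ is convex and $f_N\to0$ at every integer, then $\limsup_N|f_N(a)|\le2\epsilon$ for all real $a$.}
\label{convex}
\end{equation}
For $a\in[0,1]$ this follows by comparing $f_N(a)+\epsilon a(a-1)$ with its chords over $[0,1]$ and $[-1,0]$. Translation gives the other values of $a$.

Let two components of $U$ share an endpoint $x_0$, and let $\tau$ be smooth. Let $\sigma$ be the derivative of $\frac1L\sum_{i=L+1}^{2L}\chi_0(2^i(x-x_0))$, with $L$ large. This is a smooth charge with masses $1$ and $-1$ on the two components. As in the proof of Proposition \ref{universal}, $0\le-\mathcal I(\sigma)\le C/L$. Put
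$$
f_N(a)=\log\cZ_M(\tau+a\sigma)-\log\cZ_M(\tau).
$$
By (b), $f_N\to0$ at the integers. Since $\log H_{M,N}[\tau+a\sigma]$ is convex in $a$, (\ref{convex}) applies with $\epsilon=-\frac\beta2\mathcal I(\sigma)$. By (a), $\limsup_N|f_N(a)|$ does not depend on $L$, so it is zero. Thus any real amount of charge can be moved across $x_0$, and finitely many such moves prove (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{charges}(c) we may replace $\sum_jq_j\delta_{\mu_j}$ by an integer combination of smooth unit charges. Repeated use of Lemma \ref{charges}(b) then gives $\cZ_N(\sum_jq_j\delta_{\mu_j})\sim\cZ_{N+|q|}(0)=H_{N+|q|,N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fractional}]
Let $\tau$ be a smooth unit charge. Let $f_N(a)$ be the logarithm of the quotient of $\cZ_N(a\tau)$ by the right side of (\ref{interp}). By Lemma \ref{charges} and (\ref{second}), $f_N\to0$ at the integers. Moreover $f_N(a)+\epsilon a^2$ is convex for $\epsilon=\frac\beta2(\log\gamma-\mathcal I(\tau))$. The arcsine law on the cut has $\mathcal I=\log\gamma$. Truncating and smoothing it, we can make $\epsilon$ arbitrarily small. Now (\ref{convex}) and Lemma \ref{charges}(c) give $f_N(|q|)\to0$, which is (\ref{FF}).

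For the three classical weights, $H_{M,N}$ is a product of gamma functions by Selberg's integral \cite{ForresterBook}. Stirling's formula shows that the limit in (\ref{second}) is $2^{-\beta}$ in the Hermite case and $4^{-\beta}$ in the other two. The cuts are $[-1,1]$ and $[0,1]$ respectively, as required.
\end{proof}

In the Hermite case the same calculation gives $H_{N+1,N}/H_{N,N}\sim\pi A(1)N^{\beta/2}(4e)^{-\beta N/2}$. Together with $\rho(x)=\frac2\pi\sqrt{1-x^2}$, this yields (\ref{Hermite}).

\subsection{Fractional charges on two cuts}\label{example}
\begin{prop}
Let $\beta=2$, $\Omega=\R$, $w=1$ and $V(x)=x^4/4-3x^2/2+3$, so that the cuts are $1\le|x|\le\sqrt5$. Take $q=(\frac12,\frac12)$ and $\mu=(-t,t)$ with $1<t<\sqrt5$. Along even $N$, the quotient of the left side of (\ref{FF}) by the right side tends to $(1+\sqrt5)/2$.
\end{prop}
\begin{proof}
Let $R_M$ be the quotient of the squared norms of the monic orthogonal polynomials of degrees $M$ and $M-1$ for $\omega_N$. Bleher and Its \cite{BI} proved that, when $M/N\to1$,
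$$
R_M=\tfrac12\big(3-(-1)^M\sqrt5\big)+o(1).
$$
Let $N=2n$. Let $D_k^\pm$ be the Hankel determinants of order $k$ for the weights $y^{\pm1/2}\omega_N(\sqrt y)$ on $(0,\infty)$, and let $\tilde D_k^\pm$ be those with the extra factor $|y-t^2|$. Since $\omega_N$ is even,
$$
\mathcal H_{N,2,q}(\mu)=\frac{\tilde D_n^-\tilde D_n^+}{(2n+1)D_{n+1}^-D_n^+},\qquad R_{N+1}=\frac{D_{n+1}^+D_n^-}{D_n^+D_{n+1}^-}.
$$
Both half-line weights have the single cut $[1,5]$, with $\gamma=1$ and density $\rho(\sqrt y)/\sqrt y$. They satisfy (\ref{second}) because $R_MR_{M+1}\to1$. Theorem \ref{fractional} therefore gives
$$
\tilde D_n^\pm\sim\big(nD_n^\pm D_{n+1}^\pm\big)^{1/2}\,\frac{A(1/2)}{[t^{\pm1}\omega_N(t)]^{1/2}}\Big(\frac{\rho(t)}{2\pi nt}\Big)^{1/4}.
$$
Hence
$$
\mathcal H_{N,2,q}(\mu)\sim\sqrt{R_{N+1}}\;\frac{A(1/2)^2}{2\,\omega_N(t)}\Big(\frac{\rho(t)}{2\pi nt}\Big)^{1/2}.
$$
The factor following $\sqrt{R_{N+1}}$ is the right side of (\ref{FF}), and $\sqrt{R_{N+1}}\to(1+\sqrt5)/2$.
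\end{proof}

This failure is consistent with the theta functions found in \cite{CFWW}. In general, for integral $|q|$, Lemma \ref{charges} shows that the quotient of the two sides of (\ref{FF}) is asymptotic to a sequence that depends on $q$ and $\mu$ only through the charges of the cuts modulo one.

\end{document}
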